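\documentclass[a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\Om}{\Omega}

\begin{document}

\title[The orbit method over local function fields]{The orbit method for algebraic groups\\ over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

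\begin{abstract}
We extend the orbit method of Kirillov and Duflo to all linear algebraic groups over local fields of positive characteristic. The coadjoint representation is replaced by a canonical space of flags of characters, which we show to be of finite type. For unipotent groups of any nilpotence length this gives a character formula, a Plancherel formula, and a finite composition series of the group C*-algebra with continuous-trace subquotients.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field of characteristic $p>0$. The aim of this paper is an orbit method for the unitary representations of an arbitrary linear algebraic group over $F$, and in particular for unipotent groups of any nilpotence length.

In characteristic zero such a theory is classical. Kirillov \cite{Kir} and Moore \cite{Moo} identified the dual of a unipotent group with its space of coadjoint orbits. Duflo \cite{Duf} showed that the dual of a general algebraic group is fibred over the orbits of the linear forms of unipotent type, the fibres being twisted duals of reductive groups. The strength of these results is that the parameters form a single finite dimensional algebraic object. This is what leads to the Plancherel formula, and to the finite composition series of the C*-algebra of a nilpotent Lie group \cite{Dix,Ped}.

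In characteristic $p$ there is in general no exponential map and no Levi decomposition. The literature covers
\begin{enumerate}
\item groups of nilpotence length less than $p$, by Howe \cite{How} and by Echterhoff and Kl\"uver \cite{EK} (the regularity condition in \cite{EK} is not automatic, see \cite{CC});
\item certain semidirect products with the groups $\exp(\mathfrak n)$, where $\mathfrak n$ is an $F$-Lie algebra of length less than $p$, by Echterhoff, Li and Nest \cite{ELN};
\item the groups $1+J$ for nilpotent associative algebras $J$, by Boyarchenko \cite{Bo2};
\item the type I problem for two-step groups, by Caprace and Carter \cite{CC}.
\end{enumerate}
Even in case (1) the parameter space is the Pontryagin dual of a Lie ring, which need not be an $F$-vector space.

We shall use a different parameter space. Let $\Om$ be the separable closure of $F$, let $\mathbf G\subseteq \SL_n$ be a smooth $F$-group, and put $G=\mathbf G(\Om)$. A linear form $\varphi$ on a Lie algebra enters the orbit method through the characters which it defines on suitable subgroups. We discard $\varphi$ and keep these characters. Thus we consider chains
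$$x=\big((A_0,\alpha_0),(A_1,\alpha_1),(A_2,\alpha_2),\dots\big),\qquad \{1\}=A_0\subseteq A_1\subseteq A_2\subseteq\cdots,$$
of split unipotent subgroups with characters. The group $A_{i+1}$ is determined canonically by the preceding pairs, and $\alpha_{i+1}$ is any extension of $\alpha_i$ (Definition \ref{def-flag}). Every chain is stationary after $n^2$ steps. We call the set $X$ of all chains the {\em coadjoint space} of $G$.

A point $x\in X$ determines groups
$$A_x\subseteq W_x\subseteq N_x\subseteq H_x .$$
Here $(A_x,\alpha_x)$ is the last pair of the chain, $H_x$ is the stabilizer of $x$, $N_x$ is the split unipotent radical of $H_x$, and $W_x$ is the radical of the commutator form which $\alpha_x$ defines on $N_x$. We write $\Irr(H,\alpha)$ for the set of classes of irreducible unitary representations of a group $H$ in which a given normal subgroup acts by the character $\alpha$.

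The subgroups which occur are algebraic only after Weil restriction along a power of Frobenius. We use the word {\em constructible} in the corresponding sense (see \S\ref{sec-prel}). A constructible set is thus the set of $\Om$-points of a finite disjoint union of $F$-varieties. Our main results are the following.

\begin{theorem}\label{thm-main}
Let $\mathbf G$ be a linear algebraic group over $F$.
\begin{enumerate}
\item The coadjoint space $X$, the action of $G$ on $X$, and the families of groups $A_x,W_x,N_x,H_x$ are constructible over $F$.
\item For every finite separable extension $E$ of $F$, the {\em Kirillov map}
$$(x,\tau)\mapsto\pi_{x,\tau}:=\ind_{H_x(E)}^{G(E)}\tau,\qquad x\in X(E),\quad \tau\in\Irr(H_x(E),\alpha_x),$$
is a bijection from the set of $G(E)$-orbits of pairs $(x,\tau)$ onto $\widehat{G(E)}$.
\item For $x\in X(E)$, the group $N_x/A_x$ is a vector group, $W_x(E)/A_x(E)$ is compact, and $Q_x:=H_x/N_x$ is quasi-reductive. Every character $\chi$ of $W_x(E)$ extending $\alpha_x$ lies under a unique irreducible representation $\rho_\chi$ of $N_x(E)$, and its stabilizer $Q_\chi$ has finite index in $Q_x(E)$. The set $\Irr(H_x(E),\alpha_x)$ is parametrized by the $Q_x(E)$-orbits of pairs $(\chi,\sigma)$, where $\sigma$ is an irreducible projective representation of $Q_\chi$ with multiplier inverse to the Mackey obstruction of $\rho_\chi$.
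\end{enumerate}
\end{theorem}

So the dual is a disjoint union of {\em packets} $\Pi_O=\{\pi_{x,\tau}: x\in O\}$, indexed by the rational orbits $O$ in one space of finite type, and the same space serves for all $E$. The finiteness in part (1) has the following topological consequence. The density assumption is harmless, since $\mathbf G$ may be replaced by the Zariski closure of $G(F)$.

\begin{theorem}\label{thm-series}
Suppose that $G(F)$ is Zariski dense in $\mathbf G$. There are a finite partition of $X$ into invariant constructible sets $Y_1,\dots,Y_m$ and ideals
$$0=I_0\subseteq I_1\subseteq\dots\subseteq I_m=C^*(G(F))$$
such that each $Y_j(F)$ is a locally compact $G(F)$-space and the following hold.
\begin{enumerate}
\item $I_j/I_{j-1}$ is isomorphic to a quotient of $C_0(Y_j(F))\rtimes G(F)$, whose irreducible representations are exactly those induced from the pairs $(x,\tau)$ with $x\in Y_j(F)$.
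\item If $\mathbf G$ is unipotent, then $I_j/I_{j-1}$ is Morita equivalent to a commutative C*-algebra, the space $Y_j(F)/G(F)$ is Hausdorff, and $\pi_{x,\tau}\mapsto G(F)x$ is a local homeomorphism from the spectrum of $I_j/I_{j-1}$ onto it.
\end{enumerate}
\end{theorem}

The space $X(F)$ is an iterated bundle of affine spaces, and so carries a natural measure $dx$. The analogue of the Fourier transform on the Lie algebra is
$$\widehat f(x)=\int_{A_x(F)}f(a)\alpha_x(a)\,da,\qquad f\in C_c^\infty(G(F)).$$
The measures are normalized in \S\ref{sec-char}.

\begin{theorem}\label{thm-char}
Let $\mathbf G$ be unipotent, and write $dx=\int\mu_O\,dm(O)$ with invariant measures $\mu_O$ on the orbits $O\subseteq X(F)$. Then all irreducible unitary representations of $G(F)$ are admissible, and for all $f\in C_c^\infty(G(F))$ and all orbits $O$ we have
$$\sum_{\pi\in\Pi_O}d_\pi\tr\pi(f)=\int_O\widehat f\,d\mu_O,\qquad\quad
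f(1)=\int_{X(F)/G(F)}\ \sum_{\pi\in\Pi_O}d_\pi\tr\pi(f)\;dm(O).$$
Here $d_\pi>0$ is the formal degree of $\tau$ if $\pi=\pi_{x,\tau}$, and each sum has only finitely many nonzero terms.
\end{theorem}

In particular $G(F)$ is CCR in this case; compare the questions in \cite{Bo2,BE}. Two limits of the theorems should be mentioned. As in Duflo's theory, the twisted duals of the groups $Q_\chi$ are taken as given. For unipotent $\mathbf G$ these groups are compact, and Example \ref{ex-finite} shows that some such ingredient is unavoidable. Moreover, we do not describe how the different strata of the dual are glued together.

The chains above adapt Drinfeld's reduction process for finite nilpotent groups \cite{BD}, which is related to \cite[Proposition 5]{How}. Over finite fields, geometric versions of this process and the resulting packets are due to Boyarchenko \cite{Bo1} and Deshpande \cite{Des}. Our split and wound groups play the roles of their connected and finite groups. The use of the Cartier operator and of Frobenius Weil restrictions in the duality of commutative unipotent groups goes back to Kato \cite{Kat}. What we add is that all characters in the process are {\em polynomial phases} of bounded complexity. This allows us to carry out the whole process inside the first-order theory of $\Om$.

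We begin in \S\ref{sec-prel} with preliminaries on constructible groups, and we study polynomial phases in \S\ref{sec-phases}. The coadjoint space is constructed in \S\ref{sec-X}. The three theorems are proved in \S\ref{sec-Kir}, \S\ref{sec-top} and \S\ref{sec-char}, and examples follow in \S\ref{sec-ex}. Two computations with polynomials are deferred to the appendix.

\section{Some preliminaries on constructible groups}\label{sec-prel}

We view $F$ as a finite separable extension of $F_0=\mathbb F_p((t))$. The letter $E$ always denotes a finite extension of $F$ in $\Om$, and $(a;b)=aba^{-1}b^{-1}$. For $r\geq0$, every $x\in\Om$ has a unique expansion
$$x=\sum_{0\le j<p^r}t^jx_j^{p^r},$$
and we put $\lambda^r(x)=(x_j)_j$. The map $\lambda^r$ is additive and restricts to a homeomorphism $E\to E^{p^r}$. We apply it coordinatewise to tuples.

A {\em $\lambda$-polynomial} is a polynomial in $\lambda^r(x)$ for some $r$. It is then a polynomial in $\lambda^{r'}(x)$ for all $r'\geq r$. Such functions are closed under composition and are continuous on $E$-points. A set is {\em $\lambda$-closed} if it is the zero set of finitely many $\lambda$-polynomials, and {\em constructible} if it is a Boolean combination of such sets. A map, or a family of sets, is constructible if its graph is. Coefficients lie in $F$ unless we say otherwise.

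\begin{remark}\label{rem-SCF}
We need the following facts on the structure $(\Om,+,\cdot,t,\lambda^1)$; see \cite{Del}.

{\bf (a)} It eliminates quantifiers, so every set defined by a first-order formula with parameters in $F$ is constructible. It also eliminates imaginaries, so the classes of a constructible equivalence relation are the fibres of a constructible map.

{\bf (b)} Let $\KK$ be an $|F|^+$-saturated elementary extension. For a tuple $b$ in $\KK$, let $F\langle b\rangle$ be the field generated by $F$ and all $\lambda^r(b)$. Then $\KK$ is separable over $F\langle b\rangle$, and the separable closure of $F\langle b\rangle$ is an elementary substructure of $\KK$. By Galois theory, the value of a constructible map at $b$ therefore lies in $F\langle b\rangle$. In particular, constructible maps send $E$-points to $E$-points.
\end{remark}

A {\em stratification} of a constructible set $B$ is a finite partition into constructible {\em pieces} $B_1,\dots,B_m$ such that each $B_1\cup\dots\cup B_j$ is the complement in $B$ of a $\lambda$-closed set.

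\begin{lemma}\label{lem-spread}
Let $\mathcal F$ be a set of first-order formulas over $F$. Suppose that for every $b\in B(\KK)$ there are $\Phi\in\mathcal F$ and a tuple $c$ in $F\langle b\rangle$ such that $\Phi(b,c)$ holds. Then $B$ has a stratification such that on each piece one formula $\Phi(b,c(b))$ holds throughout, where the entries of $c(b)$ are quotients of $\lambda$-polynomials whose denominators do not vanish on the piece.
\end{lemma}
\begin{proof}
For each $\Phi$ and each tuple $c(\cdot)$ of such quotients, the set where $c(b)$ is defined and $\Phi(b,c(b))$ holds is constructible. These sets cover $B(\KK)$, so by saturation finitely many of them do. Now partition $B$ according to which of the finitely many $\lambda$-polynomials defining them vanish, and order the parts by the number of those which vanish.
\end{proof}

We call this {\em spreading out}. The coefficients $c(b)$ are continuous on the $E$-points of each piece, for every $E$. In particular, every constructible map is continuous on the pieces of some stratification.

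Let $H\subseteq\SL_n(\KK)$ be a subgroup which is constructible over $k=F\langle b\rangle$. Via $\lambda^r$ we identify $\SL_n(\KK)$ with the $\KK$-points of the Weil restriction of $\SL_n$ along the $r$-th power of Frobenius. For large $r$, the subgroup $H$ is Zariski constructible there, and hence closed. So it is the group of $\KK$-points of a smooth $k$-group $\mathbf H$, namely the Zariski closure of its separable points. We call $\mathbf H$ a {\em model} of $H$. Quotients are formed in models with a common $r$. The same conventions apply with $\Om$ in place of $\KK$.

An additive polynomial $P=\sum_iP_i(y_i)$ is {\em anisotropic} if all $P_i$ are nonzero and the sum $\sum_ic_iy_i^{p^{m_i}}$ of their leading terms has no nontrivial zero in $\KK$.

\begin{remark}\label{rem-groups}
We shall use the following results. For (a)--(c) see \cite[Appendix B]{CGP} and \cite[Chapter V]{Oes}.

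{\bf (a)} A smooth connected unipotent $k$-group has a largest split subgroup. It is normal, and its formation commutes with separable extensions. The quotient is {\em wound}, that is, it receives no nonconstant map from the affine line. A wound group has a normal series whose factors are zero schemes of anisotropic additive polynomials.

{\bf (b)} A split unipotent group is an affine space as a variety, and its torsors over affine schemes are trivial. If it is commutative and killed by $p$, then it is a vector group. Homogeneous spaces of unipotent groups are affine.

{\bf (c)} A torus can only act trivially on a wound group.

{\bf (d)} A smooth affine $E$-group $\mathbf Q$ is {\em quasi-reductive} if it has no nontrivial split unipotent normal subgroup. Then $\mathbf Q(E)=M\,\mathbf S(E)M$ for a split torus $\mathbf S$ and a compact set $M$. This follows from the Cartan decomposition in \cite{Sol} and the compactness of $Z_{\mathbf Q}(\mathbf S)(E)/\mathbf S(E)$ for maximal split $\mathbf S$.

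{\bf (e)} If a linear algebraic $E$-group acts on an $E$-variety, then the orbits of its group of $E$-points are locally closed \cite[6.8 and 6.15]{BZ}. In particular, a $\lambda$-polynomial homomorphism has closed range on $E$-points.
\end{remark}

Let $H^u$ be the largest normal unipotent subgroup of $H$. It is the kernel of the action of $H$ on the composition factors of $\KK^n$. Equivalently, $h\in H^u$ if and only if $(h-1)a$ is nilpotent for all $a$ in the linear span of $H$, which is a first-order condition.

Let $H^s$ be the set of all values of $\lambda$-polynomial maps, with arbitrary coefficients, from affine spaces to $H^u$ which send $0$ to $1$. After $\lambda$-expansion of the variables, such a map is a morphism into a given model. So by (a) and (b), $H^s$ is the largest split subgroup of any model of $H^u$. It is the image of a $\lambda$-polynomial bijection $\theta:\KK^d\to H^s$ defined over $k$ with $\theta(0)=1$, and $H/H^s$ is quasi-reductive. We say that $H$ is {\em split} if $H=H^s$.

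\begin{lemma}\label{lem-tower}
Let $H\subseteq L$ be unipotent groups, constructible over $k$, and let $N=H^s$. Let $z$ be a system of affine coordinates on $\mathbf L/\mathbf H$, viewed as a map on $L$ whose fibres are the cosets $uH$. Then there are $\lambda$-polynomial maps $\rho:L\to N$ and $w_j:L\to\KK^{e_j}$, $0\le j\le l$, defined over $k$, such that
\begin{enumerate}
\item $u\rho(u)^{-1}$ is a polynomial in $z(u),w_0(u),\dots,w_l(u)$;
\item each coordinate of $w_0$ satisfies a monic equation whose coefficients are polynomials in $z$;
\item for $j\geq1$ there is an anisotropic $P_j$ such that $P_j(w_j)$ is a polynomial in $z,w_0,\dots,w_{j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a series $\mathbf H^0=\mathbf H_0\supseteq\dots\supseteq\mathbf H_l=\mathbf N$ with $\mathbf H_{j-1}/\mathbf H_j=\ker P_j$. The map $\mathbf L/\mathbf H_0\to\mathbf L/\mathbf H$ is finite, and we take for $w_0$ a system of coordinates on $\mathbf L/\mathbf H_0$. The map $\mathbf L/\mathbf H_j\to\mathbf L/\mathbf H_{j-1}$ is a torsor under $\ker P_j$ over an affine base. Since vector group torsors over this base are trivial, it is the pullback of $P_j:\mathbf G_a^{e_j}\to\mathbf G_a$ along a regular function. This gives $w_j$. Finally, $\mathbf L\to\mathbf L/\mathbf N$ has a section $s$, and we put $\rho(u)=s(uN)^{-1}u$.
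\end{proof}

\begin{corollary}\label{cor-family}
Let $(H_b)_{b\in B}$ be a constructible family of groups.
\begin{enumerate}
\item The family $(H_b^s)$ is constructible, and the parametrizations $\theta$ spread out.
\item Suppose that $H_b\subseteq L_b$ for a constructible family of unipotent groups $L_b$. Then the maps $z$ spread out over a stratification with the following property. If $b$ ranges over a compact set of $E$-points of one piece, $u\in L_b(E)$, and $z_b(u)$ stays bounded, then $u\in M\,H^s_b(E)$ for a fixed compact set $M$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we may replace $H_b$ by $H_b^u$ and take $L_b=H_b$. We spread out the following statement: $\theta$ is a bijection onto a subgroup $N$ of $H_b$, $\theta(0)=1$, the fibres of $z$ are the cosets of $H_b$, and the conclusions of the lemma hold.

This statement implies $N=H_b^s$. Clearly $N\subseteq H_b^s$. Conversely, let $\gamma$ be a $\lambda$-polynomial map from an affine space into $H_b$ with $\gamma(0)=1$. After $\lambda$-expansion all $w_j\circ\gamma$ are polynomials. The map $z\circ\gamma$ is constant, and hence so is $w_0\circ\gamma$. A polynomial curve on which an anisotropic polynomial is constant is itself constant, since otherwise its terms of highest weighted degree would give a nontrivial zero of $\sum c_iy_i^{p^{m_i}}$. Hence all $w_j\circ\gamma$ are constant, and $\gamma$ takes its values in $N$.

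For (2), weighted homogeneity and compactness give $|\sum c_iy_i^{p^{m_i}}|\geq\delta\max_i|y_i|^{p^{m_i}}$ on $E$-points, with $\delta>0$ locally uniform in the coefficients. So $w_0(u),\dots,w_l(u)$ are successively bounded, and then so is $u\rho(u)^{-1}$.
\end{proof}

\section{Polynomial phases}\label{sec-phases}

A character of a unipotent group may have order larger than $p$, so linear forms and a character of $F$ cannot suffice. Let $\OO$ be the $p$-adic completion of $\mathbb Z_p[[t]][t^{-1}]$. It is a discrete valuation ring with residue field $F_0$. Let $\OO_E$ be its unramified extension with residue field $E$, and let $\OO_\Om=\bigcup_E\OO_E$.

The substitution $t\mapsto t^p$ extends uniquely to a lift $\phi$ of Frobenius on $\OO_\Om$. Every $a\in\OO_E$ is uniquely of the form $\sum_{0\le j<p}t^j\phi(a_j)$, and we define the {\em Cartier operator} by $C(a)=a_0$. It satisfies $C(a\phi(b))=C(a)b$. Let $\operatorname{ct}$ denote the constant term of a Laurent series, and put
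$$\epsilon_E:\OO_E[p^{-1}]/\OO_E\to\mathbb T,\qquad \epsilon_E(a)=\exp\big(2\pi i\operatorname{ct}(\operatorname{Tr}_{\OO_E/\OO}a)\big).$$
Since $C$ commutes with the trace and preserves constant terms, we have $\epsilon_E\circ C=\epsilon_E$. We identify $E$ with $p^{-1}\OO_E/\OO_E$. Then $\epsilon_E$ restricts to a nontrivial continuous character $\psi_E$ of $E$, and
\begin{equation}\label{eq-C}
\psi_E(cy^p)=\psi_E(C(c)y).
\end{equation}

\begin{definition}
For $y\in\Om$ with lift $\tilde y\in\OO_\Om$ put $[y]_l=\tilde y^{p^l}\bmod p^l$. This does not depend on the lift. Let $\A_l$ be the $\OO_F$-algebra of functions $\Om^m\to\OO_\Om/p^l$ generated by the $[g]_l$, where $g$ runs through the $\lambda$-polynomials. A {\em phase of level $l$} is a function $\Om^m\to\OO_\Om[p^{-1}]/\OO_\Om$ which belongs to $p^{-l}\A_l$.
\end{definition}

Phases are stable under $\lambda$-polynomial substitutions, and $\epsilon_E\circ f$ is continuous on $E^m$ for every phase $f$.

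\begin{remark}\label{rem-phases}
{\bf (a)} A $\lambda$-polynomial $g$ with $\lambda^l(g)=(g_j)$ has the lift $\hat g=\sum_jt^j[g_j]_l\in\A_l$. This lift vanishes wherever $g$ does. In particular, the phases of level one are the $\lambda$-polynomials.

{\bf (b)} Fix $l'\geq l$. Every $\lambda$-polynomial is a polynomial in the $y_i^{p^{l'}}$, where $y=\lambda^r(x)$ and $r$ is large. Hence every element of $\A_l$ is a polynomial in the $\tilde y_i^{p^{l'}}$.

Taking $l'=l+1$, we see that $\A_{l+1}\to\A_l$ is onto. So the phases form a group, and every phase is $p$ times a phase. Since $\tilde y^{p^{l+1}}\equiv\phi(\tilde y^{p^l})\bmod p^l$, this group is stable under $C$. Finally, a polynomial in the $\tilde y_i^{p^{l'}}$ vanishes modulo $p$ only if its coefficients do. So a phase of level $l>1$ which is killed by $p^{l-1}$ has level $l-1$.
\end{remark}

The next proposition turns analytic conditions on characters into algebraic ones.

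\begin{proposition}\label{prop-test}
Let $f(b,x)$ be a phase on $\Om^e\times\Om^m$ with $f(b,0)=0$. There are a $\lambda$-closed set $B$ and a $\lambda$-polynomial map $\xi$ such that for all $E$ and all $b\in E^e$:
\begin{enumerate}
\item $\epsilon_E(f(b,\cdot))$ is identically $1$ on $E^m$ if and only if $b\in B$;
\item if $\epsilon_E(f(b,\cdot))$ is a character of $E^m$, then it equals $x\mapsto\psi_E(\xi(b)\cdot x)$.
\end{enumerate}
\end{proposition}

We split the proof into two lemmas. Call a polynomial {\em reduced} if none of its monomials $y^\mu$ has all exponents divisible by $p$. If $R$ is a polynomial without constant term, then replacing repeatedly $cy^{p\mu}$ by $C(c)y^\mu$ gives a reduced polynomial $R^\flat$. The function $R-R^\flat$ is $C-1$ applied to a $\lambda$-polynomial. The first lemma is proved in the appendix.

\begin{lemma}\label{lem-reduced}
If $R$ is a nonzero reduced polynomial over $E$, then $\psi_E\circ R$ is not constant.
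\end{lemma}

\begin{lemma}\label{lem-normal}
Let $f$ be as in the proposition. There are a $\lambda$-closed set $B'$, an integer $r$, and a reduced polynomial $R_b(y)$ whose coefficients are $\lambda$-polynomials in $b$, with the following property. For $b\in E^e$ we have $\epsilon_E(f(b,\cdot))^p=1$ if and only if $b\in B'$, and in this case $\epsilon_E(f(b,x))=\psi_E(R_b(\lambda^rx))$.
\end{lemma}
\begin{proof}
We use induction on the level $l$. For $l=1$ we write $f$ as a polynomial in $y=\lambda^rx$ and reduce it. For $l>1$, the same procedure gives
$$p^{l-1}f=g+(C-1)h,\qquad g(b,x)=R'_b(\lambda^rx),$$
where $R'_b$ is reduced and $h$ is a $\lambda$-polynomial with $h(b,0)=0$. The phase
$$f'=f-p^{-l}\hat g-(C-1)p^{-l}\hat h$$
is killed by $p^{l-1}$, so it has level $l-1$. If $\epsilon_E(f(b,\cdot))^p=1$, then $R'_b=0$ by Lemma \ref{lem-reduced}. If $R'_b=0$, then $\epsilon_E(f(b,\cdot))=\epsilon_E(f'(b,\cdot))$. So we apply the induction hypothesis to $f'$ and add the equations $R'_b=0$.
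\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-test}]
For (1) take $B=\{b\in B':R_b=0\}$. In (2) we have $b\in B'$. Every character is $\psi_E$ of a linear form in $y=\lambda^rx$, so $R_b$ is linear by Lemma \ref{lem-reduced}. The coordinates of $y$ are the $C^r(t^{-j}x_i)$, and $\psi_E(cC^r(t^{-j}x_i))=\psi_E(c^{p^r}t^{-j}x_i)$. This gives $\xi$.
\end{proof}

Our second tool, also proved in the appendix, produces extensions of characters. We write $\delta f(x,x')=f(x+x')-f(x)-f(x')$.

\begin{proposition}\label{prop-cocycle}
Let $\omega(b,x,x')$ be a phase on $\Om^e\times\Om^m\times\Om^m$ with $\omega(b,0,0)=0$. There is a phase $f(b,x)$ with $f(b,0)=0$ such that $\epsilon_E\circ\omega(b,\cdot,\cdot)=\epsilon_E\circ\delta f(b,\cdot,\cdot)$ for all $E$ and all $b\in E^e$ for which the left hand side is a symmetric $2$-cocycle on $E^m$.
\end{proposition}

\begin{definition}
Let $A\subseteq\SL_n(\Om)$ be a split group. An {\em algebraic character} $\alpha$ of $A$ is given by a phase $f$ on the space of matrices, defined with $A$ over some $E$, such that $f(1)=0$ and $\epsilon_E\circ f$ is a character of $A(E)$. Two phases are identified if they give the same character. We denote this character of $A(E)$ by $\alpha$ as well.
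\end{definition}

Neither the condition on $f$ nor the identification changes when $E$ is enlarged. To see this, compose with a parametrization of $A$ and apply Proposition \ref{prop-test}(1).

\section{The coadjoint space}\label{sec-X}

\begin{definition}\label{def-flag}
We define recursively the set $X_i$ of {\em flags of length $i$}. The only flag of length $0$ is $(\{1\},1)$. Let $x=((A_0,\alpha_0),\dots,(A_i,\alpha_i))$ be a flag. Write $(A_x,\alpha_x)$ for its last pair and $H_x$ for its stabilizer under conjugation by $G$. Put
\begin{align*}
N_x&=H_x^s,\\
Z_x&=\{z\in N_x: z^p\in A_x\text{ and }(z;N_x)\subseteq A_x\}^s,\\
W_x&=\{w\in Z_x:\text{the algebraic character }z\mapsto\alpha_x((w;z))\text{ of }Z_x\text{ is trivial}\},\\
A_x^+&=W_x^s.
\end{align*}
The {\em successors} of $x$ are obtained by appending a pair $(A_x^+,\alpha)$, where $\alpha$ is an algebraic character extending $\alpha_x$. They make up $X_{i+1}$. We call $x$ {\em terminal} if $A_x^+=A_x$. The {\em coadjoint space} is $X=X_{n^2}$.
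\end{definition}

By induction, $A_x$ is a split normal subgroup of $H_x$. Hence $A_x\subseteq A_x^+\subseteq W_x\subseteq Z_x\subseteq N_x$, and all these groups are normal in $H_x$. Since $\alpha_x$ is $H_x$-invariant, $\alpha_x((w;z))$ is multiplicative in $w\in N_x$ and in $z\in Z_x$. No choices enter the definition, so $G$ acts on $X_i$ by conjugation.

\begin{proposition}\label{prop-X}
Each $X_i$ can be identified with a constructible set in such a way that the action of $G$ and the above families of groups are constructible. For $x\in X_i(E)$, the successors of $x$ in $X_{i+1}(E)$ form an affine space $E^d$, and they correspond bijectively to the continuous characters of $A_x^+(E)$ which extend $\alpha_x$.
\end{proposition}
\begin{proof}
We use induction on $i$. We include in the hypothesis that, on the pieces of a stratification, the groups $A_j$ have spread out parametrizations, and the $\alpha_j$ are given by phases $f_j(c(x),\cdot)$ with $f_j$ defined over $F$ and $c$ constructible.

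By Proposition \ref{prop-test}(1) and elimination of quantifiers, the relation $gx=x'$ is constructible. Hence so is the family $(H_x)$. Corollary \ref{cor-family} shows that $(N_x)$ and $(Z_x)$ are constructible. Proposition \ref{prop-test}(1) then gives the same for $(W_x)$, and Corollary \ref{cor-family} gives it for $(A_x^+)$.

The quotient $A_x^+/A_x$ is split, commutative and killed by $p$. By Remark \ref{rem-groups}(b) there are a $\lambda$-polynomial homomorphism $q_x:A_x^+\to\Om^d$ with kernel $A_x$ and a $\lambda$-polynomial section $s_x$ with $s_x(0)=1$. This holds over $F\langle x\rangle$ for every $x\in X_i(\KK)$, so $q_x$ and $s_x$ spread out.

For $x\in X_i(E)$ the function
$$(v,v')\mapsto\alpha_x\big(s_x(v)s_x(v')s_x(v+v')^{-1}\big)$$
is a cocycle on $E^d$. It is symmetric, because $\alpha_x$ is trivial on commutators of $A_x^+(E)$. On each piece it is given by a phase with constructible parameters. Let $f_x(v)$ be the phase provided by Proposition \ref{prop-cocycle}. Then
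\begin{equation}\label{eq-ext}
\alpha_{x,\xi}\big(a\,s_x(v)\big)=\alpha_x(a)\,\epsilon_E(-f_x(v))\,\psi_E(\xi\cdot v),\qquad a\in A_x(E),\quad v\in E^d,
\end{equation}
is a character for every $\xi\in E^d$, and it is given by a phase of the required form. Two continuous extensions of $\alpha_x$ differ by a character of $E^d$. So \eqref{eq-ext} lists every extension exactly once. As $E$ is arbitrary, the successors of $x$ are parametrized by $\xi\in\Om^d$, and $X_{i+1}$ is the constructible set of pairs $(x,\xi)$.
\end{proof}

In particular, a point $x\in X_i(E)$ is determined by the pairs $(A_j(E),\alpha_j)$, and $H_x(E)$ is their stabilizer in $G(E)$.

Dimension cannot be used to bound the length of the recursion, since it grows under Weil restriction. We use two other invariants.

\begin{lemma}\label{lem-terminal}
Every $x\in X$ is terminal and satisfies $Z_x=N_x$.
\end{lemma}
\begin{proof}
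For a flag $x$ put $N^{(1)}=N_x$, and let $N^{(j+1)}$ be generated by $(N_x;N^{(j)})$ and the $p$-th powers of elements of $N^{(j)}$. Since $N_x$ is conjugate to a group of unitriangular matrices, $N^{(n)}$ is trivial. Let $\ell(x)<n$ be the least $\ell\geq0$ with $N^{(\ell+1)}\subseteq A_x$.

Suppose that $\ell=\ell(x)\geq2$. We claim that $N^{(\ell)}\subseteq A_x^+$. By induction on $j$, every element of $N^{(j)}$ is a value of a $\lambda$-polynomial map from an affine space into $N^{(j)}$ which sends $0$ to $1$. Hence $N^{(\ell)}\subseteq Z_x$. The map $w\mapsto\alpha_x((w;\cdot))|_{Z_x}$ is a homomorphism from $N_x$ to an abelian group killed by $p$, so it is trivial on $N^{(2)}$. Thus $N^{(\ell)}\subseteq W_x$, and therefore $N^{(\ell)}\subseteq W_x^s$. This proves the claim. In particular, a terminal flag has $\ell(x)\le1$, which means that $Z_x=N_x$.

Let $m(x)$ be the number of composition factors of the $H_x$-module $\Om^n$, and let $x'$ be a successor of $x$. Then $m(x)\le m(x')\le n$. Suppose that $m(x')=m(x)$. Then $H^u_{x'}\subseteq H^u_x$, and hence $N_{x'}\subseteq N_x$. If $\ell(x)\geq2$, the claim gives $\ell(x')<\ell(x)$. If $\ell(x)\le1$, then $Z_x=N_x$ fixes $x'$. Hence $N_{x'}=N_x$ and $W_{x'}=W_x$, so $x'$ is terminal.

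Among the $n^2+1$ truncations of a flag of length $n^2$ there are $n+1$ consecutive ones with the same value of $m$. By the above, one of them is terminal, and then so are all later ones.
\end{proof}

\section{The Kirillov map}\label{sec-Kir}

We use Mackey's theorem \cite{Mac} in the following form. Let $A$ be a closed normal subgroup of a second countable locally compact group $H$. Let $T$ be a closed invariant set of characters of $A$ in which all $H$-orbits are locally closed. Then induction is a bijection from the orbits of pairs $(\alpha,\tau)$, with $\alpha\in T$ and $\tau\in\Irr(H_\alpha,\alpha)$, onto the classes of irreducible representations of $H$ whose restriction to $A$ has spectrum in $T$.

\begin{lemma}\label{lem-orbits}
Let $x\in X_i(E)$. The orbits of $H_x(E)$ on the space $E^d$ of successors of $x$ are locally closed. They are closed if $\mathbf G$ is unipotent.
\end{lemma}
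\begin{proof}
By \eqref{eq-ext} and Proposition \ref{prop-test}(2), the action $H_x\times\Om^d\to\Om^d$ is $\lambda$-polynomial over $E$. So the functions $\xi\mapsto(h\xi)_j$, $h\in H_x$, span a finite dimensional $H_x$-stable space $V$, which is defined over $E$. Its matrix coefficients can be computed by evaluation at finitely many points, so they are $\lambda$-polynomials in $h$. Thus $V^*$ is an algebraic representation of a model of $H_x$. Since $V$ contains the coordinate functions, evaluation embeds $E^d$ equivariantly and homeomorphically into $V^*(E)$. Now apply Remark \ref{rem-groups}(e).

For the second assertion we show, by induction on the dimension, that a unipotent group $H(E)$ has closed orbits in every algebraic representation. Let $v_0\ne0$ be a fixed vector, and suppose that $h_\nu v$ converges. Modulo $Ev_0$ the orbit of $v$ is closed, and hence homeomorphic to $H(E)/H_1(E)$, where $H_1$ is the stabilizer. After passing to a subsequence and multiplying by a convergent sequence, we may thus assume that $h_\nu\in H_1(E)$. But $h\mapsto hv-v$ is an algebraic homomorphism $H_1(E)\to Ev_0$, so it has closed range.
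\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part (1) is Proposition \ref{prop-X}. By the lemma, Mackey's theorem applies to $A_x^+(E)\subseteq H_x(E)$ and the set of extensions of $\alpha_x$. It identifies $\Irr(H_x(E),\alpha_x)$ with the set of $H_x(E)$-orbits of pairs $(x',\tau')$, where $x'$ is a successor of $x$ and $\tau'\in\Irr(H_{x'}(E),\alpha_{x'})$. Induction in stages now gives (2) for every $X_i$, and in particular for $X$.

For (3) we drop the index $x$. By Lemma \ref{lem-terminal} we have $Z=N$ and $W^s=A$. So $N/A$ is a vector group, and $W(E)/A(E)$ is compact by Corollary \ref{cor-family}(2). Let $q:N\to\Om^d$ be the quotient map. By Proposition \ref{prop-test}(2) there is an additive $\lambda$-polynomial map $\beta:\Om^d\to\Om^d$, with kernel $q(W)$, such that
\begin{equation}\label{eq-beta}
\alpha((u';u))=\psi_E\big(\beta(q(u))\cdot q(u')\big),\qquad u,u'\in N(E).
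\end{equation}
Its range on $E$-points is closed. By skew-symmetry this range is the annihilator of $q(W(E))$. Hence the commutator form identifies $N(E)/W(E)$ with its Pontryagin dual. By the Stone--von Neumann theorem \cite[Theorem 3.3]{BK}, every representation of $N(E)$ in which $W(E)$ acts by $\chi$ is a multiple of one irreducible representation $\rho_\chi$.

The extensions $\chi$ form a principal homogeneous space under the discrete group $D$ dual to $W(E)/A(E)$. Mackey's theorem for $W(E)\subseteq H(E)$, together with his description of the representations which restrict to a multiple of $\rho_\chi$ \cite[\S8]{Mac}, gives the stated parametrization.

It remains to see that the $Q(E)$-orbit of $\chi$ is finite. Write $Q(E)=M\,\mathbf S(E)M$ as in Remark \ref{rem-groups}(d). The torus $\mathbf S$ acts trivially on the wound group $(\mathbf W/\mathbf A)^0$ and on the group of components. So for $w\in W/A$, the map $s\mapsto(s;w)$ is a homomorphism from a torus to a unipotent group, and is trivial. Therefore $\mathbf S(E)$ acts on the $\chi$ by translations, through a continuous homomorphism $\mathbf S(E)\to D$. This factors through the compact group $\mathbf S(E)/\mathbf S(E)^p$, so it has finite range. Since $M$ is compact, the orbit is finite.
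\end{proof}

\section{Continuity of the Kirillov map on strata}\label{sec-top}

In this section $G(F)$ is Zariski dense in $\mathbf G$. It is then dense in every model of $G$. Indeed, Weil restrictions of $\mathbf G^0$ are smooth and connected \cite[A.5.9]{CGP}, and the $F$-points of such a group are dense.

We give $X_i(E)$ the Fell topology for pairs of subgroups and characters (see \cite[\S6]{EK}). Thus $(A_\nu,\alpha_\nu)\to(A,\alpha)$ if the graphs of the $\alpha_\nu$ converge to the graph of $\alpha$ in the space of closed subgroups of $G(E)\times\mathbb T$. This topology is metrizable, and $G(E)$ acts continuously.

\begin{definition}
A {\em stratum} is a $G$-invariant constructible set $Y\subseteq X_i$ which has a constructible subset $U$, called a {\em chart}, such that for every $E$:
\begin{enumerate}
\item $U(E)$ is open in $Y(E)$, and $Y(E)=G(E)U(E)$;
\item on $U(E)$ the Fell topology is locally compact and agrees with the topology given by the coordinates.
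\end{enumerate}
A {\em refinement} of $Y$ is a finite partition into strata $Y_1,\dots,Y_m$ such that all sets $(Y_1\cup\dots\cup Y_j)(E)$ are open in $Y(E)$.
\end{definition}

The charts show that $Y(E)\to Y(E')$ is continuous for $E\subseteq E'$.

\begin{lemma}\label{lem-refine}
Every stratification $U_1,\dots,U_m$ of a chart of $Y$ gives a refinement $Y_1,\dots,Y_m$ such that $Y_j$ has a chart contained in $U_j$.
\end{lemma}
\begin{proof}
Put $U_{\le j}=U_1\cup\dots\cup U_j$, and let $y\in Y(E)\cap GU_{\le j}$. The set of $g\in G$ with $gy\in U_{\le j}$ is constructible over $E$, and for some $E'$ its $E'$-points form a nonempty open set. In a suitable model it therefore contains all $\Om$-points of a nonempty Zariski open set. So it meets $G(F)$. Hence $(GU_{\le j})(E)=G(E)U_{\le j}(E)$, which is open. Now take $Y_j=GU_{\le j}\smallsetminus GU_{\le j-1}$, with chart $U_j\cap Y_j$.
\end{proof}

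Thus, after refinement, we may assume that any given spread out data are continuous on the charts.

Let $Y$ be a stratum. For $y\in Y(F)$, the representation $\pi_{y,\tau}$ forms a covariant pair with the representation $P$ of $C_0(Y(F))$ given by $(P(\varphi)\eta)(g)=\varphi(gy)\eta(g)$. Let $\widehat G_Y$ be the set of all these $\pi_{y,\tau}$. Let $D_Y$ be the image of $C_0(Y(F))\rtimes G(F)$ in $\prod_{\pi\in\widehat G_Y}\mathcal B(H_\pi)$.

\begin{proof}[Proof of Theorem \ref{thm-series}(1)]
We show by induction on $i$ that $X_i$ has a partition into strata $Y_j$, and $C^*(G(F))$ has a chain of ideals $I_j$, such that $I_j/I_{j-1}$ has spectrum $\widehat G_{Y_j}$ and the image of $I_j$ in the product over $\widehat G_{Y_j}$ is $D_{Y_j}$. This is trivial for $i=0$.

The assertion survives refinement. Indeed, an open invariant subset of $Y(F)$ gives an ideal of $D_Y$, on which $\pi_{y,\tau}$ is nonzero exactly if $y$ lies in that subset. So let $Y$ be one of the strata, and assume that $q_u,s_u,f_u$ in \eqref{eq-ext} depend continuously on $u$ in its chart $U$. Let $T$ be the preimage of $Y$ in $X_{i+1}$.

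Formula \eqref{eq-ext} shows that $(u,\xi)\mapsto(A_u^+(E),\alpha_{u,\xi})$ is continuous on $U(E)\times E^d$. Conversely, suppose that the flags $(u_\nu,\xi_\nu)$ converge to $(u,\xi)$. Then $u_\nu\to u$, and $\psi_E(\xi_\nu\cdot v_\nu)\to\psi_E(\xi\cdot v)$ whenever $v_\nu\to v$. Hence $\xi_\nu\to\xi$. So $T$ is a stratum with chart $U\times\Om^d$. We know from \S\ref{sec-Kir} that $\widehat G_T=\widehat G_Y$, and we have to prove that $D_T=D_Y$.

Let $\varphi_1\in C_c(U(F))$ and $\varphi_2\in C_c^\infty(F^d)$, and put $\varphi(u,\xi)=\varphi_1(u)\int\varphi_2(v)\psi_F(\xi\cdot v)\,dv$. These functions and their translates span a dense subspace of $C_0(T(F))$. For $x\in T(F)$, a vector $\eta$ in the space of $\pi_{x,\tau}$ satisfies
$$\eta(a^{-1}g)=\alpha_{gx}(a)\eta(g)\qquad\text{for } a\in A_{gx}(F).$$
Also $\psi_F(\xi\cdot v)=\alpha_{u,\xi}(s_u(v))\,\epsilon_F(f_u(v))$. So if $h\in C_c(Y(F)\times G(F))$, then $P(\varphi)$ times the image of $h$ in $D_Y$ is the image of the function
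$$(u,g)\mapsto\varphi_1(u)\int\varphi_2(v)\,\epsilon_F(f_u(v))\,h(u,s_u(v)^{-1}g)\,dv,$$
which again lies in $C_c(Y(F)\times G(F))$. Since $D_T$ is the closed span of $P(C_0(T(F)))D_Y$, it is an ideal of $D_Y$. By the induction hypothesis, every irreducible representation of $D_Y$ belongs to $\widehat G_Y$, and so is nonzero on $D_T$. Thus $D_T=D_Y$.
\end{proof}

For the rest of this section $\mathbf G$ is unipotent. The main step towards part (2) is the following.

\begin{lemma}\label{lem-proper}
After refinement, every stratum $Y\subseteq X$ has the following properties, where $M\subseteq Y(F)$ is any compact set.
\begin{enumerate}
\item There is a compact $S\subseteq G(F)$ such that $g\in SN_y(F)$ whenever $g\in G(F)$ and $y,gy\in M$.
\item If $y_\nu\to y$ in $Y(F)$, then every element of $H_y(F)$ is a limit of elements of $H_{y_\nu}(F)$.
\item For every compact open subgroup $K$ there is a compact $S\subseteq G(F)$ such that $u\in A_y(F)S$ whenever $y\in M$, $u\in N_y(F)$, and $\alpha_y((u';u))=1$ for all $u'\in K\cap N_y(F)$.
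\end{enumerate}
\end{lemma}
\begin{proof}
All three properties pass to refinements, and (2) and (3) can be checked on a chart.

For (1), we first arrange that Corollary \ref{cor-family}(2) holds on the chart $U$ for the groups $H_y\subseteq G$. By Remark \ref{rem-SCF}(a) we may also assume that the $G$-orbits in $Y$ are the fibres of a map which is continuous on $U(F)$, and hence on $Y(F)$. Let
$$R=\{(y,y')\in U\times U:y'\in Gy\}.$$
The map $(y,gy)\mapsto z_y(g)$ is constructible, so it is continuous on the pieces of a stratification $R_1,\dots,R_m$ of $R$. Let $Y_j$ be the set of $y$ for which $j$ is the least index such that $Gy\times Gy$ meets $R_j$. If $(gy,g'y)\in R_j$, then $(gy_1,g'y_1)\in R_1\cup\dots\cup R_j$ for all $y_1$ near $y$. So the $Y_j$ form a refinement, with charts $U\cap Y_j$.

Suppose now that $y_\nu\to y$ and $g_\nu y_\nu\to y'$ in $Y_j(F)$, where we may assume that $y\in U$. It suffices to show that $g_\nu$ is bounded modulo $N_{y_\nu}(F)$. We have $y'\in Gy$, so there are $E$ and $g,g'\in G(E)$ with $(gy,g'y')\in R_j$. For large $\nu$, the pairs $(gy_\nu,g'g_\nu y_\nu)$ lie in $R_j$. Hence $z_{gy_\nu}(g'g_\nu g^{-1})$ is bounded. By Corollary \ref{cor-family}(2), $g_\nu$ is bounded modulo $N_{y_\nu}(E)$. Thus $z_{y_\nu}(g_\nu)$ is bounded, and the same corollary over $F$ proves (1).

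For (2), a model of $H_y$ is smooth. So it is covered by finitely many principal open sets, on each of which it is the zero set of polynomials with independent differentials. We spread this out and apply the implicit function theorem with continuous parameters.

For (3), let $z_y$ be the map of Lemma \ref{lem-tower} for $W_y\subseteq N_y$, and let $\beta_y$ and $q_y$ be as in \eqref{eq-beta}, with $q_y$ and a section spread out. For $y\in Y(\KK)$, the map $\beta_y(q_y(u))\mapsto uW_y$ is a constructible homomorphism. On a suitable model of its domain it is regular on a dense open set, and by translation it is regular everywhere. Hence $z_y=\zeta_y\circ\beta_y\circ q_y$ for a $\lambda$-polynomial map $\zeta_y$ over $F\langle y\rangle$, which we spread out. For $y$ in a compact subset of the chart, $q_y(K\cap N_y(F))$ contains a fixed neighbourhood of $0$. By \eqref{eq-beta}, the condition on $u$ therefore bounds $\beta_y(q_y(u))$, and hence $z_y(u)$. Since $W_y^s=A_y$, Corollary \ref{cor-family}(2) finishes the proof.
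\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-series}(2)]
We now write $G,Y,H_y,\dots$ for the sets of $F$-points. Suppose that $y_\nu\to y$ and $g_\nu y_\nu\to y'$. By part (1) of the lemma we may assume, after passing to a subsequence and changing $g_\nu$ by elements of $N_{y_\nu}$, that $g_\nu$ converges. So the orbit relation is closed, and $Y/G$ is Hausdorff. If $y'=y$, then by part (2) we may even assume that $g_\nu\to1$. This gives:

\smallskip\noindent
$(*)$ If $K$ is a compact open subgroup, then every $K$-invariant compact open subset of $Y$ is a finite disjoint union of such sets, each of which meets every $G$-orbit in at most one $K$-orbit.
\smallskip

The algebra $D=D_Y$ is a $C_0(Y/G)$-algebra, and its fibre at $O=Gy$ has spectrum $\Pi_O$. By amenability, this fibre acts faithfully in the representation induced from $(y,\alpha_y)$. The matrix coefficients of $h\in C_c(Y\times G)$ in this representation are
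$$\int_{A_y}(h_2^**h*h_1)(y,a)\,\alpha_y(a)\,da,\qquad h_1,h_2\in C_c(Y\times G).$$
They are continuous in $y$ for a continuous choice of Haar measures. Hence the set of orbits at which $h$ is nonzero is open. If $h$ defines a projection in $D$, then this set is also closed, by upper semicontinuity of the norm.

Let $u_g$ denote the canonical unitary multipliers of $D$. Let $e_K$ be the projection attached to a compact open subgroup $K$, let $M\subseteq Y$ be compact, open and $K$-invariant, and put $e=1_Me_K$. We claim that finitely many elements of $eC_c^\infty(Y\times G)e$ span every fibre of $eDe$.

Put $K_g=K\cap gKg^{-1}$. The element $e_K\varphi u_ge_K$ does not change if the function $\varphi$ is translated by $K_g$. So the fibre at $O$ is the closed span of the elements
$$d(y,g)=e_K1_{K_gy}u_ge_K,\qquad y\in O\cap M\cap gM.$$
Up to a positive factor we may replace $K_gy$ here by $V=K_0y$, for any sufficiently small open normal subgroup $K_0$ of $K$. Let $a\in A_y$. A smooth vector $\eta$ of $\pi_{y,\tau}$ satisfies $\eta(a^{-1}k)=\alpha_y(a)\eta(k)$ for $k$ near $1$, uniformly for the vectors fixed by a given open subgroup. For small $K_0$ this gives
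\begin{equation}\label{eq-a}
1_Vu_{ag}e_K=\alpha_y(a)\,1_Vu_ge_K .
\end{equation}
Hence the line spanned by $d(y,g)$ depends only on $y$ and $A_ygK$.

By part (1) of the lemma we can write $g=uk$, with $u\in N_y$ and $k$ in a fixed compact set $S$. Choose an open subgroup $K'\subseteq K$ with $k^{-1}K'k\subseteq K$ for all $k\in S$. If $u'\in K'\cap N_y$, then $u'V=V$ and $u'g=(u';u)\,g\,(k^{-1}u'k)$. Therefore, by \eqref{eq-a},
$$e_K1_Vu_ge_K=e_K1_Vu_{u'g}e_K=\alpha_y((u';u))\,e_K1_Vu_ge_K.$$
Part (3) of the lemma now gives finitely many elements $g_j$, independent of $y$, such that $d(y,g)=0$ unless $g\in\bigcup_jA_yg_jK$. Apply $(*)$ to $K_{g_j}$ and $M\cap g_jM$, and let $M_{jk}$ be the resulting sets. The elements $e_K1_{M_{jk}}u_{g_j}e_K$ span every fibre, which proves the claim.

Every compact subset of $G$ lies in a compact open subgroup. So these elements generate a finite dimensional $*$-algebra $B$, which maps onto every fibre of $eDe$. Each minimal central projection of $B$ is nonzero on an open and closed set of orbits. Hence the kernel of the map from $B$ to the fibre is locally constant. Thus $eDe$ is the section algebra of a locally trivial bundle of finite dimensional C*-algebras over the image of $M$ in $Y/G$. Its spectrum is a finite covering of that image.

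As $M$ grows and $K$ shrinks, these spectra form an increasing open cover of $\widehat D$. So $\widehat D$ is Hausdorff, it is locally homeomorphic to $Y/G$, and $D$ has continuous trace. Since $\widehat D$ has a basis of compact open sets, the Dixmier--Douady class vanishes. Hence $D$ is Morita equivalent to $C_0(\widehat D)$.
\end{proof}

\section{Characters and the Plancherel formula}\label{sec-char}

We continue to write $G,X,A_x,\dots$ for $F$-points. Give $F^d$ the Haar measure which is self-dual for $\psi_F$. In the notation of \eqref{eq-ext}, we recursively give $A_x^+$ the Haar measure $da\,dv$, and $X_{i+1}$ the measure $dx\,d\xi$. The following proposition holds for every linear algebraic group.

\begin{proposition}\label{prop-inversion}
For $f\in C_c^\infty(G)$, the function $\widehat f$ is integrable and $f(1)=\int_X\widehat f(x)\,dx$.
\end{proposition}
\begin{proof}
Define $\widehat f$ on each $X_i$ by the same formula. The function $\xi\mapsto\widehat f(x,\xi)$ is the Fourier transform of the test function
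$$v\mapsto\int_{A_x}f(as_x(v))\,\alpha_{x,0}(as_x(v))\,da.$$
So $\int\widehat f(x,\xi)\,d\xi=\widehat f(x)$. By polarization we may assume that $f$ is positive definite. Then $\widehat f\geq0$, since $A_x$ is an increasing union of compact open subgroups. Tonelli's theorem now allows us to combine the steps.
\end{proof}

Let $\mathbf G$ be unipotent. Replacing it by the Zariski closure of its $F$-points only removes some components and does not change the flags. So by Theorem \ref{thm-series}, $X/G$ is a standard Borel space and there is a Borel transversal. The torsion group $H_x$ preserves Haar measure on $A_x$. We can therefore multiply $da$ by a positive Borel function of $x$, and divide $dx$ by the same function, so that conjugation by $g$ carries the measure on $A_x$ to the measure on $A_{gx}$. We do so. Proposition \ref{prop-inversion} is not affected.

The measure $dx$ is now $G$-invariant. Indeed, at each step $d\xi$ is dual to the Haar measure $dv$ of $A_x^+/A_x$. So a change of coordinates, such as the one induced by $g\in G$, multiplies $da$ and $dx$ by mutually inverse factors. Consequently there is a disintegration $dx=\int\mu_O\,dm(O)$ with nonzero invariant measures $\mu_O$ on the orbits.

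\begin{lemma}\label{lem-finite}
Let $K$ be a compact open subgroup and $O\subseteq X_i$ an orbit. The set of $x\in O$ for which $\alpha_x$ is trivial on $K\cap A_x$ is a finite union of $K$-orbits.
\end{lemma}
\begin{proof}
By induction on $i$ we may fix the predecessor $y$ of $x$. Its successors in $O$ form one $H_y$-orbit in $F^d$. This orbit is closed by Lemma \ref{lem-orbits}, so the orbits of $K\cap H_y$ are open in it. The condition on $x=(y,\xi)$ confines $\xi$ to a coset of the annihilator of the open subgroup $q_y(K\cap A_y^+)$, and this coset is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-char}]
Fix $x\in O$ and put $H=H_x$. Choose the Haar measure on $H$ for which $\mu_O$ is the quotient measure on $G/H$.

We saw in \S\ref{sec-top} that the fibres of $eDe$ are finite dimensional. So, for a compact open subgroup $K\subseteq G$, only finitely many $\tau\in\Irr(H,\alpha_x)$ have nonzero $(K\cap H)$-fixed vectors, and these vectors form finite dimensional spaces. In particular $\Irr(H,\alpha_x)$ is discrete. The Plancherel theorem for the unimodular amenable group $H/\ker\alpha_x$ therefore gives
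\begin{equation}\label{eq-formal}
\int_{A_x}\varphi(a)\alpha_x(a)\,da=\sum_\tau d_\tau\tr\tau(\varphi),\qquad\varphi\in C_c^\infty(H),
\end{equation}
with formal degrees $d_\tau>0$.

The space of $K$-fixed vectors of $\pi_{x,\tau}$ is the sum, over the double cosets $KgH$, of the spaces of $(H\cap g^{-1}Kg)$-fixed vectors of $\tau$. A double coset can contribute only if $\alpha_{gx}$ is trivial on $K\cap A_{gx}$. By Lemma \ref{lem-finite} there are finitely many such double cosets. Hence $\pi_{x,\tau}$ is admissible, and only finitely many members of $\Pi_O$ have nonzero $K$-fixed vectors.

Put $f_g(h)=f(ghg^{-1})$ for $h\in H$. Computing the trace on the above finite sum gives the Frobenius formula
$$\tr\pi_{x,\tau}(f)=\int_{G/H}\tr\tau(f_g)\,d\mu_O(gx).$$
We multiply by $d_\tau$ and sum over $\tau$. By \eqref{eq-formal} the integrand becomes $\widehat f(gx)$, which proves the first formula. The second follows from it and Proposition \ref{prop-inversion}.
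\end{proof}

\section{Examples}\label{sec-ex}

\begin{example}
Suppose that $G$ is unipotent of nilpotence length less than $p$, and let $\mathfrak g$ be the Lie ring of $G(F)$, as in \cite{How,EK}. Let $\varphi\in\widehat{\mathfrak g}$. If $\varphi\circ\log$ restricts to $\alpha_x$ on $A_x(F)$, then it is a character on $A_x^+(F)$, because $A_x^+(F)/\ker\alpha_x$ is abelian. So $\varphi$ determines a flag. We obtain an equivariant surjection $\widehat{\mathfrak g}\to X(F)$, whose fibre over $x$ is a coset of the annihilator of $\log A_x(F)$. Up to normalization, $\widehat f(x)$ is the integral over this fibre of the Fourier transform of $f\circ\exp$. Thus $X$ is a quotient of the usual coadjoint space which continues to exist when $\mathfrak g$ does not.
\end{example}

\begin{example}
Let $p$ be any prime, and let $G$ be the fake Heisenberg group, with multiplication
$$(a,b)(a',b')=(a+a',\,b+b'+aa'^p).$$
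Its coadjoint orbits are asked about in \cite[\S3]{ELN}. The group $A_1$ is the centre, and $\alpha_1(0,b)=\psi_F(\xi b)$. For $\xi=0$ the next step gives the characters of $G/A_1$. For $\xi\neq0$, equation \eqref{eq-C} shows that $W_x/A_1$ is defined by $C(\xi a)=\xi a^p$. In the coordinates $u=\lambda^1(\xi a)$ this reads
$$u_0=\xi^{1-p}\sum_{0\le j<p}t^{jp}u_j^{p^2}.$$
This is a smooth hypersurface of dimension $p-1$, defined by an anisotropic polynomial. So the flag is terminal, and $W_x(F)/A_1(F)$ is compact and infinite. Hence $X(F)=F^\times\sqcup F$ with the trivial action. The packet of $\xi\in F^\times$ consists of the countably infinitely many representations $\rho_\chi$.
\end{example}

\begin{example}
Let $G=\GL_m\ltimes\Om^m$. Then $A_1=\Om^m$, and there are two orbits of characters. The trivial character gives a terminal flag. For a nontrivial one, $H_x/A_1$ is the affine group in dimension $m-1$, and the process repeats. Thus $X(F)$ has $m+1$ orbits, with $Q_x=\GL_j$ for $0\le j\le m$. We recover the well-known description of the dual of the mirabolic group.
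\end{example}

\begin{example}\label{ex-finite}
Let $\Gamma$ be a finite $p$-group, embedded in the $\mathbb F_p$-points of a unitriangular group $\mathbf L$. By Chevalley's theorem, $\Gamma$ is the stabilizer of a vector in some representation $V$ of $\mathbf L$. Mackey's theorem then embeds $\widehat\Gamma$ into the dual of the split unipotent group $\mathbf L(F)\ltimes V^*(F)$. So any classification for all split unipotent groups over $F$ contains a classification for all finite $p$-groups.
\end{example}

\section{Appendix on reduced polynomials}

\begin{proof}[Proof of Lemma \ref{lem-reduced}]
Suppose that $\psi_E\circ R$ is constant. Define the weight of a monomial as the sum of the base $p$ digits of its exponents. Let $s\geq1$ be the largest weight occurring in $R$, and let $T(u_1,\dots,u_s)$ be the $s$-fold difference of $R$ in the directions $u_1,\dots,u_s$.

Monomials of smaller weight contribute nothing to $T$. A monomial of weight $s$ is a product $\prod_{k=1}^sy_{i_k}^{p^{e_k}}$ in which each factor is repeated fewer than $p$ times. It contributes $\sum_{\gamma\in S_s}\prod_ku_{\gamma(k),i_k}^{p^{e_k}}$, which is nonzero. Different monomials contribute disjoint sets of monomials. So $T$ is nonzero and reduced, and $\psi_E\circ T=1$.

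Write $T=\sum_{i,e}T_{i,e}(u')\,u_{1,i}^{p^e}$, where $u'=(u_2,\dots,u_s)$. By \eqref{eq-C},
\begin{equation}\label{eq-sumC}
\sum_eC^e\big(T_{i,e}(u')\big)=0\qquad\text{for all $i$ and all $E$-points $u'$.}
\end{equation}
Choose $i$ such that some $T_{i,e}$ is nonzero, and take the largest such $e$. By \eqref{eq-sumC} we have $e>0$. Then $T_{i,e}$ is reduced, so its differential is nonzero at some $E$-point $u'$. For every small $c\in E$ we can thus solve
$$T_{i,e}(u'+v)-T_{i,e}(u')=c^{p^e}\qquad\text{with }|v|=O(|c|^{p^e}).$$
When $u'$ is replaced by $u'+v$, the term of index $e$ in \eqref{eq-sumC} changes by $c$. We have $|C(w)|=O(|w|^{1/p})$ on $E$, by the equivalence of norms on the $E^p$-vector space $E$. So all other terms change by $O(|c|^p)$. This is impossible for small $c\neq0$.
\end{proof}

The next lemma is a variant, modulo $p$-th powers, of Lazard's lemma on symmetric cocycles \cite{Laz}. Put $S(y,y')=((y+y')^p-y^p-y'^p)/p\in\mathbb Z[y,y']$.

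\begin{lemma}\label{lem-Lazard}
Let $R(y,y')$ be a symmetric homogeneous polynomial of degree $D>0$ over $\mathbb F_p$ in two tuples of variables. Suppose that
\begin{equation}\label{eq-cocycle}
R(y,y')+R(y+y',y'')-R(y',y'')-R(y,y'+y'')
\end{equation}
has zero differential. Then there are a homogeneous polynomial $P$ of degree $D$ and constants $a_i$, which vanish unless $D=p$, such that $R-\delta P-\sum_ia_iS(y_i,y_i')$ has zero differential.
\end{lemma}
\begin{proof}
Put $\eta_i(y)=\frac{\partial R}{\partial y_i'}(y,0)$ and $\eta=\sum_i\eta_i\,dy_i$. Differentiating \eqref{eq-cocycle} with respect to $y''$ at $0$, and using symmetry, we get
$$\frac{\partial R}{\partial y_i'}=\eta_i(y+y')-\eta_i(y'),\qquad \frac{\partial R}{\partial y_i}=\eta_i(y+y')-\eta_i(y).$$
Thus $dR=\delta\eta$, where $\delta$ acts on forms by the three pullbacks. Equality of the mixed derivatives of $R$ shows that $\eta$ is closed. By Cartier's theorem \cite[Theorem 7.2]{Katz}, a closed polynomial $1$-form can be written as
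$$\eta=dP+\sum_ia_i(y^p)\,y_i^{p-1}dy_i$$
with unique polynomials $a_i$. Now $\delta\eta$ is exact, and $\delta(y_i^{p-1}dy_i)=dS(y_i,y_i')$. Uniqueness in the variables $(y,y')$ therefore gives $a_i(y^p+y'^p)=a_i(y^p)$. So the $a_i$ are constant, and the assertion follows by taking homogeneous parts.
\end{proof}

Both the hypothesis and the conclusion are linear in $R$. So we can choose $P$ and the $a_i$ as $\mathbb F_p$-linear functions of the coefficients of $R$, defined for all homogeneous $R$ of degree $D$. The same formulas then work over every field of characteristic $p$.

\begin{proof}[Proof of Proposition \ref{prop-cocycle}]
Call $b\in E^e$ {\em good} if $\epsilon_E\circ\omega(b,\cdot,\cdot)$ is a symmetric cocycle. Put $\vartheta(b,x)=\sum_{j=1}^{p-1}\omega(b,x,jx)$. For good $b$, the cocycle defines an abelian extension of $E^m$ by $\mathbb T$, in which $\epsilon_E(\vartheta(b,x))$ is the $p$-th power of the standard lift of $x$. Hence $\epsilon_E\circ(p\omega+\delta\vartheta)=1$.

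Choose a phase $f_1$ with $pf_1=-\vartheta$ and $f_1(b,0)=0$, and apply Lemma \ref{lem-normal} to $\omega-\delta f_1$. For good $b$ we obtain
$$\epsilon_E\big((\omega-\delta f_1)(b,x,x')\big)=\psi_E\big(R_b(y,y')\big),\qquad y=\lambda^rx,\quad y'=\lambda^rx',$$
with $R_b$ reduced. Since $\lambda^r$ is an additive bijection, it suffices to treat $R_b$ in the variables $y,y'$. We use induction on a bound $D$ for its degree, the case $D=0$ being trivial.

Let $b$ be good. By Lemma \ref{lem-reduced}, $R_b$ is symmetric and the reduction of the expression \eqref{eq-cocycle} for $R_b$ is zero. Reduction strictly lowers the degree of every monomial which it changes. So the part of degree $D$ of \eqref{eq-cocycle} has zero differential, and Lemma \ref{lem-Lazard} applies to the part of degree $D$ of $R_b$.

The resulting $P_b$ and $a_i(b)$ are $\lambda$-polynomial in $b$. With the lifts to $\A_2$ from Remark \ref{rem-phases}(a), put
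$$f_2(b,y)=P_b(y)+p^{-2}\sum_i\hat a_i(b)\,\hat y_i^{\,p}.$$
The $p$-th power of a lift does not depend on the lift modulo $p^2$. Hence $\delta f_2=\delta P_b+\sum_ia_i(b)S(y_i,y_i')$. For good $b$, the reduction $(R_b-\delta f_2)^\flat$ therefore has degree less than $D$. We discard its terms of degree $D$, which vanish for good $b$, and apply the induction hypothesis.
\end{proof}

\end{document}
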